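\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{nosep,topsep=3pt,itemsep=3pt}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The Quantum Approximate Optimization Algorithm at High Depth\\ Reaches the Algorithmic Threshold\\ for Max-$q$-XORSAT and Mixed Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Quantum Approximate Optimization Algorithm (QAOA) on regular hypergraphs of large girth, taking the degree to infinity before the depth. For MaxCut and the Sherrington-Kirkpatrick model, it was recently proved that the QAOA reaches the Parisi value in this limit. For interactions among three or more spins, convergence to the corresponding algorithmic threshold $\ALG$ has only been tested numerically. We prove that the QAOA reaches $\ALG$ for Max-$q$-XORSAT at every $q\ge2$, and for every finite mixture of such interactions. The same then holds for dense Ising spin glasses without external field. The circuit uses the standard cost operator, mixer and initial state, and its angles do not depend on the instance. Unlike the published guarantees for classical message passing, the result does not assume that the variational problem defining $\ALG$ has a minimizer. We give no bound on the depth needed for a given accuracy.
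\end{abstract}

\tableofcontents

\section{Introduction}

Small quantum devices cannot tell us how a quantum optimization algorithm will behave on very large instances. For the Quantum Approximate Optimization Algorithm (QAOA) \cite{FGG} there is a setting where this can be settled by proof. On a regular hypergraph of large girth, the depth-$p$ circuit sees the same hypertree around every clause, and its performance has a limit as the degree grows. This paper asks how good that limit becomes at high depth.

Basso, Farhi, Marwaha, Villalonga and Zhou \cite{BFMVZ} found an iteration that computes the limit for MaxCut and for Max-$q$-XORSAT. They evaluated it to $p=20$ for MaxCut and to $p=14$ for $3\le q\le6$. They conjectured that for MaxCut, or equivalently the Sherrington-Kirkpatrick (SK) model, the optimized value tends to the Parisi value. A recent preprint of OpenAI \cite{OAI} proves this conjecture.

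For even $q\ge4$ the QAOA at constant depth cannot reach the optimum \cite{CLSS,BGMZ}. The benchmark for general $q$ is instead the algorithmic threshold $\ALG$ of El Alaoui, Montanari and Sellke \cite{AMS}, an infimum of the Parisi functional over an enlarged class of order parameters. Classical message passing reaches $\ALG$ provided that this infimum is attained \cite{AMS,CHM}, and in even models no overlap-concentrated algorithm exceeds it \cite{HS}. Boulebnane et al.\ \cite{BKS} recently optimized the QAOA numerically for $q\le17$ at depths up to $80$, and for some mixtures. They describe convergence to $\ALG$ as an optimistic assumption, and they find larger gaps for mixtures than for pure models.

We prove that the QAOA reaches $\ALG$ for every $q$ and every mixture, with no assumption on the infimum. The SK theorem of Ref.~\cite{OAI} is the case $q=2$.

The plan of the proof appears, for $q=2$, in Ref.~\cite{OAI}. There a Gaussian longitudinal field is added to the circuit and used to address small classes of vertices, so that a classical algorithm can be run. The field is then produced from ordinary gates by an imperfect echo, selective rotations and long echoes. Three further ingredients are needed here.
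\begin{enumerate}
\item For $q\ge3$ the echo does not produce a longitudinal field. We show that it produces an independent interaction whose mixture polynomial is the \emph{derivative} of the original one. A field appears after $q-1$ nested uses of this fact.
\item The classical algorithm has many-body messages, and it must run on qubits that already hold output. We free those qubits temporarily by recording their contents in a small reserved set.
\item We show by a finite-dimensional convexity argument that message passing approaches $\ALG$ whether or not a minimizer exists.
\end{enumerate}

\section{Background on the QAOA and the algorithmic threshold}

Fix $q\ge2$ and weights $c_2,\dots,c_q\ge0$ with $c_q>0$. The \emph{mixture} is
\begin{equation}
\xi(t)=\sum_{k=2}^q c_k^2\,t^k/k .
\end{equation}
Consider a hypergraph on $n$ vertices in which every vertex lies in $D+1$ hyperedges of each size $k$ with $c_k>0$. Such hypergraphs exist with arbitrarily large girth. Given signs $J_e=\pm1$, let
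\begin{equation}
C=\frac1{\sqrt D}\sum_e c_{|e|}J_e\prod_{u\in e}Z_u,\qquad B=\sum_u X_u .
\end{equation}
The QAOA state is $e^{-i\beta_pB}e^{-i\gamma_pC}\cdots e^{-i\beta_1B}e^{-i\gamma_1C}\ket+^{\otimes n}$. If the girth exceeds $2p+1$, then $\ip C/n$ depends on neither the hypergraph nor the signs, because signs on a hypertree can be removed by conjugating with $X$'s \cite{BFMVZ}. Put
\begin{equation}
V_p^\xi(\gamma,\beta)=\lim_{D\to\infty}\ip C/n,\qquad \bar V_p^\xi=\sup_{\gamma,\beta}V_p^\xi(\gamma,\beta).
\end{equation}
The limit is computed in Section~\ref{sec:iter}. The sequence $\bar V^\xi_p$ is nondecreasing.

Let $\mathcal L$ be the set of right-continuous $\mu:[0,1)\to[0,\infty)$ such that $\xi''\mu$ is integrable and has bounded variation on $[0,t]$ for every $t<1$. Let $\Phi$ solve
\begin{equation}\label{eq:pde}
\Phi_t+\tfrac12\xi''(t)\big(\Phi_{xx}+\mu(t)\Phi_x^2\big)=0,\qquad \Phi(1,x)=|x|.
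\end{equation}
Following Ref.~\cite{AMS}, define
\begin{equation}
\mathcal P(\mu)=\Phi(0,0)-\frac12\int_0^1t\,\xi''(t)\mu(t)\,dt,\qquad \ALG_\xi=\inf_{\mu\in\mathcal L}\mathcal P(\mu).
\end{equation}
Restricting the infimum to nondecreasing $\mu$ gives the ground state energy. Rescaling gives $\ALG_{a^2\xi}=a\,\ALG_\xi$ for $a>0$.

\section{The QAOA on large-girth regular hypergraphs}

This section states the results. The proofs are in Sections~\ref{sec:labels}--\ref{sec:dual}.

\subsection{The main theorem}

\begin{thm}\label{thm:main}
For every mixture $\xi$,
\begin{equation}
\lim_{p\to\infty}\bar V_p^\xi\ \ge\ \ALG_\xi .
\end{equation}
\end{thm}

Max-$q$-XORSAT is the case $\xi=t^q/q$, and the quantity $\bar\nu_p^{[q]}$ of Ref.~\cite{BFMVZ} is $\sqrt{q/2}\,\bar V_p^\xi$. So for every $q\ge2$ and $\eta>0$ there are a depth $p$ and angles $(\gamma,\beta)$ with the following property. For all large $D$, on every $(D+1)$-regular $q$-uniform hypergraph of girth greater than $2p+1$ and for all signs, the expected fraction of satisfied clauses is at least
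\begin{equation}
\frac12+\big(\ALG_{t^q/2}-\eta\big)\sqrt{\frac q{2D}} .
\end{equation}

The disorder-averaged QAOA energy density of the dense Gaussian spin glass with mixture $\xi$ converges, as $n\to\infty$, to the value of the iteration \eqref{eq:iter}--\eqref{eq:itervalue} below \cite{BGMZ,BKS}. Theorem~\ref{thm:main} therefore holds for dense models too. For $q=2$ the zero-temperature order parameter is strictly increasing \cite{Chen}, so $\ALG$ is the Parisi value \cite{AMS}.

In the other direction, Refs.~\cite{CLSS,JMSS}, as combined in Ref.~\cite{CHM}, give $\ALG$ as an upper bound for the QAOA on random Max-$q$-XORSAT with even $q$ and large clause density. Granting that bound and the sparse--dense equivalence of Ref.~\cite{BGMZ}, Theorem~\ref{thm:main} gives $\lim_p\bar\nu_p^{[q]}=\ALG_{t^q/2}$ for even $q$. We do not reprove the upper bound, and nothing below uses it.

\subsection{Labelled circuits}

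Give each vertex an independent label $\ell_u$, drawn from a fixed distribution on a Euclidean space, and take the signs $J_e$ independent and uniform. A \emph{label gate} is $A=\bigotimes_uA(\ell_u)$, where $A(\cdot)$ is a measurable map into $SU(2)$. A \emph{labelled circuit} is a product
\begin{equation}
A_pe^{-i\gamma_pC}A_{p-1}\cdots A_1e^{-i\gamma_1C}A_0 .
\end{equation}
Its \emph{value} is $\lim_{D\to\infty}\E\ip C/n$ on the input $\ket+^{\otimes n}$. Labels turn out to give no extra power.

\begin{thm}\label{thm:labels}
The supremum of the values of labelled circuits equals $\lim_p\bar V_p^\xi$.
\end{thm}

\subsection{Incremental algorithms}

Let $\zeta_1,\dots,\zeta_N$ be standard normal and $\omega_1,\dots,\omega_N$ uniform on $[0,1]$, all independent. For a mean-zero function $\varphi(\zeta,\omega)\in[-1,1]$, put
\begin{equation}
M_j=\E[\varphi\mid\zeta_{\le j},\omega_{\le j}],\qquad s_j=\E M_j^2,\qquad \rho_j=\sqrt{\xi'(s_j)-\xi'(s_{j-1})}.
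\end{equation}
Call $\varphi$ a \emph{rule} if $0=s_0<s_1<\dots<s_N$, and define
\begin{equation}
\mathcal E(\varphi)=\sum_{j=1}^{N-1}\rho_j\,\E[\varphi\,\zeta_{j+1}].
\end{equation}
We will see that this is the energy of an incremental message-passing algorithm of the kind developed in Refs.~\cite{Mon,AMS,AMS2,CHM}.

\begin{thm}\label{thm:sim}
For every rule $\varphi$ and every $\eta>0$, some labelled circuit has value at least $\mathcal E(\varphi)-\eta$.
\end{thm}

\begin{thm}\label{thm:dual}
For every $N\ge2$ there is a rule with $\mathcal E(\varphi)\ge\ALG_\xi-O(N^{-1/2})$.
\end{thm}

Theorems~\ref{thm:labels}, \ref{thm:sim} and \ref{thm:dual} together give Theorem~\ref{thm:main}.

\section{Proof that labels can be removed}\label{sec:labels}

\subsection{The iteration and its spin-boson form}\label{sec:iter}

As in Ref.~\cite{BFMVZ}, index strings $a\in\{\pm1\}^{2p+1}$ in the order $1,\dots,p,0,-p,\dots,-1$, and set $\Gamma_{\pm t}=\pm\gamma_t$ and $\Gamma_0=0$. For a labelled circuit define
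\[
\mathsf f(a)=\E_\ell\Big[\ip{+|A_0^\dagger|a_1}\ip{a_1|A_1^\dagger|a_2}\cdots\ip{a_p|A_p^\dagger|a_0}\ip{a_0|A_p|a_{-p}}\cdots\ip{a_{-2}|A_1|a_{-1}}\ip{a_{-1}|A_0|+}\Big].
\]
Insert computational bases and sum over the hypertree from the leaves inward. Let $H^{(m)}_D(a)$ be the contribution of the descendants of a vertex at height $m$, so that $H^{(0)}_D=1$. After averaging over its sign, each of the $D$ or $D+1$ child hyperedges of size $k$ contributes to $H_D^{(m)}(a)$ the factor
\[
\sum_{b^1,\dots,b^{k-1}}\cos\Big[\frac{c_k}{\sqrt D}\,\Gamma\cdot(ab^1\cdots b^{k-1})\Big]\prod_{i=1}^{k-1}\mathsf f(b^i)H_D^{(m-1)}(b^i).
\]
Here $\sum_b\mathsf f(b)H_D^{(m-1)}(b)=1$, since this sum is the mean squared norm of a state on a subtree. Expanding the cosine and letting $D\to\infty$ gives
\begin{equation}\label{eq:iter}
H^{(m)}(a)=\exp\Big[-\frac12\sum_{j,k}\xi'\big(\hat G^{(m-1)}_{jk}\big)\Gamma_j\Gamma_ka_ja_k\Big],\qquad
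\hat G^{(m)}_{jk}=\sum_a\mathsf f(a)H^{(m)}(a)a_ja_k .
\end{equation}
On the central hyperedge the average over the sign gives $i\sin$ in place of $\cos$. There are $(D+1)/k$ hyperedges of size $k$ per vertex, so the value is
\begin{equation}\label{eq:itervalue}
i\sum_j\Gamma_j\,\xi\big(\hat G^{(p)}_{0j}\big).
\end{equation}

We use the spin-boson form of this iteration \cite{BKL,BKS}. On a bosonic Fock space let $Q(f)=a(f)+a^\dagger(f)$ and $W(f)=e^{-iQ(f)}$. Inner products are antilinear on the left. Then
\begin{equation}\label{eq:weyl}
\begin{gathered}
W(f)W(g)=e^{-i\Imm\ip{f,g}}W(f+g),\qquad \ip{\mathrm{vac}|W(f)|\mathrm{vac}}=e^{-\|f\|^2/2},\\
W(h)^\dagger Q(g)W(h)=Q(g)-2\Imm\ip{h,g}.
\end{gathered}
\end{equation}
Work in $L^2(\ell)\otimes\mathbb C^2\otimes\text{Fock}$ with initial vector $\Omega=1\otimes\ket+\otimes\mathrm{vac}$, and write $W(Zf)=e^{-iZQ(f)}$.

A \emph{program of order $m$} consists of gates $A_0,\dots,A_p$ and angles $\gamma_{t,i}$ for $t\le p$ and $i\le m$. Its one-particle space is an orthogonal sum of $m$ infinite-dimensional \emph{channels}. Starting from $U_1=A_0$, define recursively
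\begin{equation}\label{eq:program}
v_t=U_t^\dagger ZU_t\Omega,\quad G_{st}=\ip{v_s,v_t},\quad F_t=\sum_{i\le m}\gamma_{t,i}f_{t,i},\quad U_{t+1}=A_tW(ZF_t)U_t .
\end{equation}
Here $f_{t,i}$ is a vector in channel $i$, chosen so that $\ip{f_{s,i},f_{t,i}}=\xi^{(i)}(G_{st})$ for $s\le t$, where $\xi^{(i)}$ is the $i$th derivative. Such vectors exist by the Schur product theorem. We call $v_t$ the \emph{insertion vector} and $W(\gamma Zf_{t,i})$ a \emph{kick} in channel $i$. The value of the program is
\begin{equation}\label{eq:value}
-2\sum_{t=1}^p\gamma_{t,1}\Imm\xi(G_{t,p+1}).
\end{equation}
By \eqref{eq:weyl}, $G_{st}$ is a real-analytic function of the inner products among the $F_r$ with $r<\max(s,t)$. In particular it does not depend on the choices made.

Programs of order one are the same as labelled circuits. Indeed, expand $G_{st}$ in spin bases and apply \eqref{eq:weyl}. The result is \eqref{eq:iter}, with $\hat G_{jk}=G_{|j|,|k|}$ when $j$ precedes $k$, and with $|0|$ read as $p+1$. By the dependence just noted, induction on $m$ shows that $\hat G^{(m)}$ agrees with this matrix on indices $|j|,|k|\le m+1$. Then \eqref{eq:itervalue} equals \eqref{eq:value}.

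Call a program \emph{plain} if $A_0=1$ and $A_t=e^{-i\beta_tX}$. Since zero angles are allowed, any finite sequence of kicks and mixers is a plain program. The plain programs of order one are the QAOA circuits. The main step is the following.

\begin{lemma}\label{lem:descent}
Let $1\le m<q$. The value of a plain program of order $m+1$ is a limit of values of plain programs of order $m$.
\end{lemma}

For $q=2$ the construction below is, in outline, the seed removal of Ref.~\cite{OAI}.

\subsection{A selective rotation}

Fix $m<q$ and write $\kappa(t)=\xi^{(m)}(t)=\sum_k\kappa_kt^k$. The map $\K(v)=\bigoplus_k\sqrt{\kappa_k}\,v^{\otimes k}$ is Lipschitz on unit vectors and satisfies $\ip{\K(v),\K(v')}=\kappa(\ip{v,v'})$. We may therefore identify the channel-$m$ vector at any time with $\K(v)$, where $v$ is the insertion vector at that time.

We consider programs of bounded length that depend on a parameter $\eps\to0$. An $\eps$-dependent vector is \emph{tame} if it is a sum of boundedly many terms $c\,\ket a\otimes W(g)\mathrm{vac}$ with $|c|$ and $\|g\|$ bounded. Spin operators preserve tameness, and so do $W(g)$ and $W(Zg)$ for bounded $g$. For tame $\psi,\psi'$, equation \eqref{eq:weyl} gives two facts.
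\begin{itemize}
\item If $g,g'$ are bounded, then $Q(g)\psi$ and $Q(g)Q(g')\psi$ are bounded.
\item If $\|h-h'\|\ge c/\eps$ for a constant $c>0$, then $\ip{W(h)\psi,W(h')\psi'}$ is smaller than every power of $\eps$.
\end{itemize}
Let $\mathcal T(h)$ be the class of vectors $W(h)\psi+W(-h)\psi'$ with $\psi,\psi'$ tame. It is closed under spin operators and contains $W(Zh)\psi$.

\begin{lemma}\label{lem:select}
Suppose a plain program has so far applied the unitary $U$, and let $f=\K(U^\dagger ZU\Omega)$. Let $b=\vartheta f/\eps$ for a real constant $\vartheta$, possibly zero. Let $h$ be a combination of the channel-$m$ vectors so far, with $\|h\|=O(1/\eps)$ and $|\Imm\ip{h,f}|\ge c/\eps$. Assume that
\[
U\Omega=W(Zb)\psi+\eps\chi+o(\eps),\qquad \psi\text{ tame},\quad\chi\in\mathcal T(h).
\]
Then for any fixed $\phi$ one can append boundedly many mixers and channel-$m$ kicks, the kicks having angles $O(\eps)$, whose product $S$ satisfies
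\begin{equation}
S=1+o(\eps)\ \text{ on }\mathcal T(b),\qquad S=e^{-i\phi X}+o(1)\ \text{ on }\mathcal T(h).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma_0=Z$, $\sigma_1=e^{i\beta X}Ze^{-i\beta X}$ and $g_i=\K(U^\dagger\sigma_iU\Omega)$. Since $\|g_i-f\|=O(\beta)$, we can fix a small $\beta>0$ such that $|\Imm\ip{h,g_i}|\ge c/(2\eps)$ for $i=0,1$.

Rotations about two nonparallel axes generate $SU(2)$, and $e^{-i\phi X}$ is the group commutator of $e^{-i\phi X/2}$ and $iZ$. Hence there is a finite factorization
\begin{equation}\label{eq:word}
e^{-i\phi X}=\prod_je^{-i\alpha_j\sigma_{i_j}},\qquad\text{with}\quad\sum_{j:\,i_j=i}\alpha_j=0\quad\text{for }i=0,1 .
\end{equation}
Pulse $j$ is a kick of angle $\eta_j=-\alpha_j/(2\Imm\ip{h,g_{i_j}})=O(\eps)$, conjugated by the mixer of angle $\beta$ if $i_j=1$. Let $S_j$ be the product of the earlier pulses. Then pulse $j$ equals
\[
\exp\big(-i\eta_j\sigma_{i_j}Q(\tilde g_j)\big),\qquad \tilde g_j=\K(U^\dagger O_jU\Omega),\qquad O_j=S_j^\dagger\sigma_{i_j}S_j .
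\]

We first show that $\Imm\ip{b,\tilde g_j}=o(1)$. Assume $\vartheta\ne0$. We have $\ip{f,\tilde g_j}=\kappa(x)$, where $x=\ip{U\Omega,ZO_jU\Omega}$ and
\[
2i\Imm x=\ip{U\Omega,[Z,O_j]U\Omega}.
\]
The commutator is a bounded combination of terms that flip the spin and displace the bosons by $O(\eps)$. Between two copies of $W(Zb)\psi$, it therefore pairs displacement $b$ with $-b$, and the result is negligible. Between $W(Zb)\psi$ and $\chi$ it is also negligible, because $|\Imm\ip{h\pm b,f}|=|\Imm\ip{h,f}|$ forces $\|h\pm b\|\ge c/(\eps\|f\|)$. The remaining terms are $o(\eps)$. As $\kappa$ has real coefficients, $\Imm\kappa(x)=o(\eps)$, which proves the claim.

Now commute $W(\pm b)$ through the pulses using \eqref{eq:weyl}, and expand. For tame $\psi'$,
\begin{equation}\label{eq:first}
S_jW(\pm b)\psi'=W(\pm b)\Big(1-i\sum_{k<j}\eta_k\sigma_{i_k}Q(\tilde g_k)\Big)\psi'+o(\eps).
\end{equation}
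So $S_j=1+O(\eps)$ on $\mathcal T(b)$. Both $U\Omega$ and $\sigma_{i_j}U\Omega$ are within $O(\eps)$ of this class, and hence $\tilde g_j=g_{i_j}+O(\eps)$. By \eqref{eq:word}, $\sum_{j:i_j=i}\eta_j\tilde g_j=O(\eps^2)$ for each $i$. Applying \eqref{eq:first} to the full product gives $S=1+o(\eps)$ on $\mathcal T(b)$.

Finally, commuting $W(\pm h)$ through pulse $j$ adds $\mp2\eta_j\Imm\ip{h,\tilde g_j}=\pm\alpha_j+O(\eps)$ to its rotation angle. So on $W(\pm h)\psi'$ the operator $S$ acts as $\prod_je^{\mp i\alpha_j\sigma_{i_j}}+o(1)$. For the upper sign this is $e^{-i\phi X}$. For the lower sign it is $Xe^{-i\phi X}X=e^{-i\phi X}$, because $X$ anticommutes with $\sigma_0$ and $\sigma_1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:descent}}

Fix a target program of order $m+1$ with matrix $G$ and vectors $F_t$. Write $\theta_t=\gamma_{t,m+1}$. We may assume that every $\theta_t\ne0$ and that
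\begin{equation}\label{eq:marker}
\mathsf m_t:=\sum_{s<t}\theta_s\Imm\kappa(G_{st})\ne0\qquad(2\le t\le p+1).
\end{equation}
To see this, note that the value and each $\mathsf m_t$ are analytic in the angles, so it is enough that $\mathsf m_t$ is not identically zero. Set all angles to zero except $\theta_{t-1}=1$ and $\beta_{t-1}=\beta$. Then $G_{t-1,t}=\cos2\beta-ie^{-2\kappa'(1)}\sin2\beta$. Since $\kappa'(1)>0$, we get $\mathsf m_t\neq0$ for small $\beta>0$.

\paragraph{The simulating program.} Let $\Theta_t=(-1)^t\theta_t/(2\eps)$. Replace layer $t$ of the target by these steps:
\begin{enumerate}[label=(\alph*)]
\item the target's kicks in channels $1,\dots,m$;
\item a channel-$m$ kick of angle $\Theta_t$;
\item the mixer of angle $\eps$ if $t=1$, and Lemma~\ref{lem:select} with $\phi=\pi/2$ if $t>1$;
\item a channel-$m$ kick of angle $-\Theta_t$;
\item the mixer of angle $\beta_t$;
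\item Lemma~\ref{lem:select} with $\phi=-\beta_t$.
\end{enumerate}
We check the hypotheses of Lemma~\ref{lem:select} as we go. From now on $v_t$ is the insertion vector of the simulating program at the start of layer $t$, and $v_t'$ is the one after step (c). Kicks commute with $Z$, so they do not change insertion vectors. Let $f_t=\K(v_t)$ and $f_t'=\K(v_t')$. Write step (a) as $W(ZF_t^{\rm old})$, and put
\[
\tilde F_t=F_t^{\rm old}+\Theta_t(f_t-f_t'),\qquad d_t=\frac{(-1)^t}{2\eps}\sum_{s<t}\theta_s(f_s+f_s').
\]
Thus $d_1=0$ and $d_{t+1}=-d_t-\Theta_t(f_t+f_t')$.

Let $\Psi$ be the state just before step (c) of layer 1, and let $U_*$ be the unitary up to and including that step. Put $\chi=-iX\Psi$ and $y=U_*^\dagger Z\chi=U_*^\dagger Y\Psi$, a unit vector. Since $e^{i\eps X}Ze^{-i\eps X}=Z+2\eps Y+O(\eps^2)$,
\begin{equation}\label{eq:create}
U_*\Omega=\Psi+\eps\chi+O(\eps^2),\qquad v_1'-v_1=2\eps y+O(\eps^2).
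\end{equation}
The vector $\Psi$ is $W(\Theta_1Zf_1)$ applied to a tame vector, so $\ip{\Psi,X\Psi}=o(1)$. Hence $\ip{\chi,\Psi}=o(1)$ and $\ip{y,v_1}=o(1)$.

\paragraph{The induction.} Let $V$ denote the evolution since $U_*$. We claim that at the start of layer $t$, for $2\le t\le p+1$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item For $s<t$ we have $v_s'-v_s=2(-1)^{s-1}\eps y+o(\eps)$. Layer $s$ acts on tame vectors as $e^{-i\beta_sX}W(Z\tilde F_s)$, up to a scalar phase and an error $O(\eps)$.
\item $V\Psi=\psi+o(\eps)$ and $V\chi=W(Zd_t)\psi'+o(1)$ with $\psi,\psi'$ tame. Also $VZ\chi=(-1)^tZV\chi+o(1)$.
\item $\ip{y,v_s}=o(1)$ and $\ip{v_r,v_s}=G_{rs}+o(1)$ for $r,s\le t$.
\end{enumerate}

Suppose these hold at some $t$ with $2\le t\le p$. By (i) and (iii), $\eps\Imm\ip{d_t,f_t}\to(-1)^t\mathsf m_t\ne0$. So after steps (a) and (b), Lemma~\ref{lem:select} applies with $b=\Theta_tf_t$ and $h=d_t+b$. The operator $S^\dagger ZS-Z$ is $o(\eps)$ on $\mathcal T(b)$ and $-2Z+o(1)$ on $\mathcal T(h)$. By (ii),
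\[
v_t'-v_t=-2\eps\,U_*^\dagger V^\dagger ZV\chi+o(\eps)=2(-1)^{t-1}\eps y+o(\eps).
\]
For $t=1$ this is \eqref{eq:create}, and the rest of the argument covers $t=1$ as well.

It follows that $\tilde F_t$ is bounded. By \eqref{eq:weyl}, steps (a)--(d) act on tame vectors as a phase times $W(Z\tilde F_t)$, with error $O(\eps)$ if $t=1$ and $o(\eps)$ if $t>1$. After step (d), $V\Psi$ is tame up to $o(\eps)$. Also $V\chi=W(Zd_{t+1})\psi'+o(1)$ for a tame $\psi'$, because $XW(Zh)=W(-Zh)X$.

Next we identify the interaction that has been produced. Let $\delta_s=v_s'-v_s$. For $r,s\le t$ we have $\ip{\delta_r,v_s}=o(\eps)$ and $\ip{\delta_r,\delta_s}=4(-1)^{r+s}\eps^2+o(\eps^2)$. Taylor expansion of $\kappa$ gives $\ip{f_r'-f_r,f_s}=o(\eps)$ and
\begin{align*}
\ip{f_r'-f_r,f_s'-f_s}&=\kappa'(\ip{v_r,v_s})\ip{\delta_r,\delta_s}+\kappa''(\ip{v_r,v_s})\ip{\delta_r,v_s}\ip{v_r,\delta_s}+O(\eps^3)\\
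&=4(-1)^{r+s}\eps^2\kappa'(G_{rs})+o(\eps^2).
\end{align*}
Since $\kappa'=\xi^{(m+1)}$, the echoes behave as a new orthogonal channel:
\begin{equation}\label{eq:derivative}
\ip{\tilde F_r,\tilde F_s}\longrightarrow\sum_{i\le m}\gamma_{r,i}\gamma_{s,i}\,\xi^{(i)}(G_{rs})+\theta_r\theta_s\,\xi^{(m+1)}(G_{rs})=\ip{F_r,F_s}.
\end{equation}

Let $U$ and $v$ be the unitary and the insertion vector after step (e), and let $U_s$ be the unitary at the start of layer $s\le t$. Then
\[
\ip{v_s,v}=\ip{(UU_s^\dagger)ZU_s\Omega,\ ZU\Omega}.
\]
Up to $o(1)$, both arguments are obtained by applying layers to tame vectors, and the scalar phases cancel. So \eqref{eq:derivative} gives $\ip{v_s,v}\to G_{s,t+1}$.

By \eqref{eq:marker}, Lemma~\ref{lem:select} now applies at step (f) with $b=0$ and $h=d_{t+1}$. It changes tame vectors by $o(\eps)$, changes $v$ by $O(\eps)$, and cancels step (e) on $\mathcal T(d_{t+1})$. On the images of $\chi$ and $Z\chi$, each layer after the first has thus acted, up to $o(1)$, by kicks and one spin flip. This proves (i) and (ii) at $t+1$. Statement (iii) follows because
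\[
\ip{y,v_{t+1}}=\ip{VZ\chi,ZV\Psi}+o(1)=\pm\ip{\chi,\Psi}+o(1)=o(1).
\]

\paragraph{The value.} By (iii), the terms of \eqref{eq:value} that come from step (a) converge to the target's value. If $m>1$ there are no other terms. If $m=1$, the pulses of Lemma~\ref{lem:select} add $O(\eps)$, and steps (b) and (d) together add $O(|\Theta_t\ip{\delta_t,v_{p+1}}|)=o(1)$. This proves Lemma~\ref{lem:descent}. \qed

\subsection{Proof of Theorem~\ref{thm:labels}}

Every QAOA circuit is a labelled circuit, which gives one inequality. For the other, Lemma~\ref{lem:descent} applied $q-1$ times shows that every plain program of order $q$ has value at most $\lim_p\bar V_p^\xi$.

Use only channels $1$ and $q$. Since $\xi^{(q)}$ is a positive constant, all vectors $f_{t,q}$ coincide. In the vacuum, $g=Q(f_{t,q})$ is a nondegenerate Gaussian variable, and it commutes with every operator in the program. So these programs are the labelled circuits with label $g$ whose gates are words in $e^{-i\beta X}$ and $e^{-i\theta gZ}$.

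Now take any labelled circuit. As $|g|$ has no atoms, we may realize the label as a function of $|g|$, so the gates are functions $A_t(g)$ of $g>0$. Extend them by $A_t(-g)=XA_t(g)X$. This replaces $\mathsf f(a)$ by $\frac12(\mathsf f(a)+\mathsf f(-a))$, which does not affect \eqref{eq:iter}. Words obey the same symmetry.

Write $A_t=e^{-iH_t}$ with $H_t$ bounded and measurable, and approximate $H_t$ in probability by continuous functions. Lemma~\ref{lem:control}(a) in the Appendix then shows that $A_t$ is a limit in probability of words. The value is continuous in $\mathsf f$, so the theorem follows. \qed

\section{Proof that labelled circuits run incremental algorithms}\label{sec:sim}

We prove Theorem~\ref{thm:sim}. The functional $\mathcal E$ is continuous in $L^2$. After applying the Ornstein--Uhlenbeck semigroup in $\zeta$ for a short time, we may assume that $\varphi$ has bounded first and second $\zeta$-derivatives.

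Fix hypergraphs whose girth tends to infinity with $D$. All limits in $D$ in this section are taken along one free ultrafilter. This is harmless, since the value of a labelled circuit is an ordinary limit. For a random array $x=(x_u)$ put $\|x\|=\lim_D\frac1n\E\sum_u|x_u|$.

The label of $u$ has four independent parts: a \emph{colour} uniform on $[0,1]$, a standard normal $\zeta^1_u$, a copy $\omega_u$ of $\omega$, and a number $\tau_u$ uniform on $[-1,1]$. For a set $S$ of colours, $|S|$ is its measure, and $u\in S$ means that the colour of $u$ is in $S$.

We will use the following consequence of Hoeffding's inequality and a union bound. Given $2^{O(n)}$ fixed vectors $(a_e)$, with probability at least $1-e^{-n}$ they all satisfy
\begin{equation}\label{eq:union}
\Big|\sum_eJ_ea_e\Big|=O\big(\sqrt n\,\|a\|_2\big).
\end{equation}
The exceptional event will be negligible, because $n\ge D$ and the quantities involved are $O(\sqrt D)$ per vertex. For example, simultaneously for all strings $z,z'$,
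\begin{equation}\label{eq:energycont}
|C(z)-C(z')|=O\Big(\sqrt{n\,\mathrm{dist}(z,z')}\Big),
\end{equation}
where $\mathrm{dist}$ is Hamming distance. We bound sums $\sum_u|x_u|$ in the same way, by writing them as $\max_{y\in\{\pm1\}^n}\sum_uy_ux_u$.

\subsection{The classical algorithm}

Let $\Lambda$ be a set of deleted colours. Put $\zeta^1_{u\to e}[\Lambda]=\zeta^1_u$ and, for $1\le j<N$,
\begin{equation}\label{eq:mp}
\zeta^{j+1}_{u\to e'}[\Lambda]=\frac1{\rho_j\sqrt D}\sum_{\substack{e\ni u,\ e\ne e'\\ e\setminus u\text{ avoids }\Lambda}}c_{|e|}J_e\Big(\prod_{v\in e\setminus u}M^j_{v\to e}[\Lambda]-\prod_{v\in e\setminus u}M^{j-1}_{v\to e}[\Lambda]\Big),
\end{equation}
where $M^j_{v\to e}[\Lambda]=M_j(\zeta_{v\to e}[\Lambda],\omega_v)$. Define $\zeta_u[\Lambda]$ by the same formula with no hyperedge $e'$ omitted.

On a hypertree the summands in \eqref{eq:mp} are independent, centered and bounded. The functions $M_j$ are Lipschitz in $\zeta$. So induction on $j$ gives
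\begin{equation}\label{eq:stable}
\E\big|\zeta^j_{u\to e}[\Lambda]-\zeta^j_{u\to e}[\Lambda']\big|^2=O(|\Lambda\triangle\Lambda'|),
\end{equation}
and the same bound for $\zeta_u$.

\begin{lemma}\label{lem:energy}
The string $z^0_u=\sgn\big(\varphi(\zeta_u[\emptyset],\omega_u)-\tau_u\big)$ satisfies $\lim_D\E C(z^0)/n=\mathcal E(\varphi)$.
\end{lemma}

\begin{proof}
We claim that $\zeta_{u\to e}[\emptyset]$, which is independent of $\omega_u$, converges in law to a standard normal vector. Suppose this holds for the first $j$ coordinates. Since $\E M_iM_{i'}=s_{\min(i,i')}$, the brackets in \eqref{eq:mp} for steps $i\le j$ are uncorrelated in the limit, with variances $s_i^{|e|-1}-s_{i-1}^{|e|-1}$. We have $\sum_kc_k^2(s_i^{k-1}-s_{i-1}^{k-1})=\rho_i^2$, so the central limit theorem gives the claim for $j+1$ coordinates.

Fix $e$ of size $k$. Averaging over the $\tau_u$ replaces $z_u^0$ by $\varphi$. For $u\in e$, the difference $\zeta_u-\zeta_{u\to e}$ is the single term of \eqref{eq:mp} that contains $J_e$. The pairs $(\zeta_{u\to e},\omega_u)$, $u\in e$, are independent of each other and of $J_e$. Expanding to first order and using $\E[\varphi M_j]=s_j$ gives
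\[
\sqrt D\;\E\Big[J_e\prod_{u\in e}z^0_u\Big]\longrightarrow k\,c_k\sum_{j=1}^{N-1}\frac{s_j^{k-1}-s_{j-1}^{k-1}}{\rho_j}\,\E[\partial_{\zeta_{j+1}}\varphi].
\]
Multiply by $c_k/k$, sum over $k$, and integrate by parts.
\end{proof}

\subsection{Operations on product states}

A \emph{configuration} $P=(P_u)$ is an array of rank-one qubit projectors, which may depend on $D$, the signs and the labels. It is \emph{classical} on a set of colours if its projectors there are $Z$ eigenprojectors. We then speak of its bits $z_u$. Define the defect operator
\[
\mathcal N_P=\frac1n\sum_u(1-P_u).
\]
Write $P\leadsto P'$ if for every $\eta>0$ there are a labelled circuit $U$ and an $\eta'>0$ such that, for all instance-dependent states $\psi$,
\[
\lim_D\E\ip{\psi,\mathcal N_P\psi}<\eta'\quad\Longrightarrow\quad\lim_D\E\ip{U\psi,\mathcal N_{P'}U\psi}<\eta .
\]
This relation is transitive: choose the later circuit first. It is also closed under limits of $P'$ in the mean distance between projectors.

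Fix $P$ and a set of colours $T$. A real array $(x_u)_{u\in T}$ is \emph{available on $T$} if the following holds for every real $\gamma$, every Pauli matrix $\sigma$, and every $\tilde P$ that agrees with $P$ outside $T$. We have $\tilde P\leadsto\tilde P'$, where $\tilde P'$ is obtained from $\tilde P$ by applying $e^{-i\gamma x_u\sigma}$ at each $u\in T$. Available arrays form a vector space that is closed in $\|\cdot\|$ and contains all functions of the label.

\begin{lemma}\label{lem:field}
Let $c_k>0$, let $T,S_1,\dots,S_{k-1}$ be disjoint, and let $P$ be classical on $S=\bigcup_iS_i$ with bits $z^*$. Define
\[
h_u(z)=\frac{c_k}{\sqrt D}\sum_{e=\{u,v_1,\dots,v_{k-1}\},\ v_i\in S_i}J_e\,z_{v_1}\cdots z_{v_{k-1}}\qquad(u\in T).
\]
Then $h(z^*)$ has finite norm and is available on $T$.
\end{lemma}

\begin{proof}
The norm is finite by \eqref{eq:union}. After conjugating by a label gate we may take $\sigma=Z$. Split the colours into finitely many cells of measure at most $\delta$, compatibly with $T$ and the $S_i$. Group the hyperedges by the set of cells that they meet an odd number of times.

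Conjugating $C$ by $X$ on a union of cells multiplies the groups by distinct characters. All these conjugates commute. By Fourier inversion, a labelled circuit can apply $e^{-i\gamma C'}$ exactly, where $C'$ is the sum of any chosen groups. Choose the groups whose odd cells are one cell of $T$ and one of each $S_i$. Then
\[
C'=\sum_{u\in T}Z_uh_u(Z)+C'',
\]
where each hyperedge of $C''$ has two vertices in a common cell. If $C''$ has $\delta'nD$ hyperedges, then $\E\delta'=O(\delta)$.

Let $h_u'(Z)$ be the coefficient of $Z_u$ in $C'$, and set $h_u=0$ for $u\notin T$. For $u\in S$ the projector $\tilde P_u'=\tilde P_u$ commutes with $C'$. For other $u$, on each basis state $z$ of the remaining qubits, $e^{i\gamma C'}\tilde P'_ue^{-i\gamma C'}$ is within $2|\gamma|\,|h_u'(z)-h_u(z^*)|$ of $\tilde P_u$.

Apply \eqref{eq:union} to $h(z)-h(z^*)$ for all pairs of strings, and separately to the fields of $C''$. This gives
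\[
e^{i\gamma C'}\mathcal N_{\tilde P'}e^{-i\gamma C'}\le\mathcal N_{\tilde P}+O(|\gamma|)\big(\sqrt{\mathcal N^S}+\sqrt{\delta'}\big),
\]
where $\mathcal N^S\le\mathcal N_{\tilde P}$ is the diagonal operator that counts defects in $S$, divided by $n$. Take expectations, use Jensen's inequality, and choose $\delta$ and $\eta'$ small.
\end{proof}

\begin{lemma}\label{lem:function}
Let $x^1,\dots,x^k$ have finite norm and be available on $T$. If $F(x,\ell)$ is bounded, measurable, and Lipschitz in $x$ uniformly in $\ell$, then $F(x_u,\ell_u)$ is available. So is $\sgn(x^1_u-t)$, for all $t$ outside a countable set that depends only on $x^1$.
\end{lemma}

\begin{proof}
By transitivity we can apply any word in label gates and the rotations $e^{-i\gamma x^i_u\sigma}$. By Lemma~\ref{lem:control}(b), such words approximate $e^{-i\gamma F\sigma}$ uniformly for $x\in[-K,K]^k$. The fraction of vertices outside this cube is $O(1/K)$. This proves the first claim.

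The sign is a limit in $\|\cdot\|$ of Lipschitz functions of $x^1$ whenever
\[
\lim_{r\to0}\lim_D\tfrac1n\E\,\#\{u:|x^1_u-t|\le r\}=0 .
\]
The left side sums to at most one over distinct $t$, so it is nonzero for only countably many.
\end{proof}

If an array of signs $s_u$ is available and $P$ is classical on $T$, then $e^{-i\pi(1-s_u)X/4}$ multiplies each bit by $s_u$. Doing this again restores the bits.

\subsection{Borrowing occupied qubits}

Qubits that already hold output must also carry messages for the others. We clear them for a while and then restore them, in the spirit of reversible and catalytic computation \cite{Ben,BCKLS}. The estimate that makes this possible is of a kind familiar from one-bit compressed sensing \cite{PV}.

\begin{lemma}\label{lem:clear}
Let $S,R,I_1,\dots,I_{q-2}$ be disjoint sets of positive measure, with $|S|=\delta$. Suppose $P$ is classical on them, with arbitrary bits $z$ on $S$ and bits $+1$ on the others. Then $P\leadsto P'$, where $P'$ differs from $P$ only on $S\cup R$, is classical there, and has bits $z'$ on $S$ with
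\[
\|z'-1\|=O\big(\delta^{3/2}|R|^{-1/2}\big).
\]
The implied constant is absolute. The operation can be undone, and neither it nor its inverse depends on the configuration outside these sets.
\end{lemma}

\begin{proof}
Call a hyperedge of size $q$ a \emph{link} if it has one vertex in each of the $q$ sets. Let $u(e)\in S$ and $w(e)\in R$ be its vertices in $S$ and $R$. Put $\alpha=(q-1)!\prod_i|I_i|$, $d=\alpha\delta D$ and $d'=\alpha|R|D$. With sums over links, define
\[
y_w=\sgn\Big(\frac1{\sqrt d}\sum_{e\ni w}J_ez_{u(e)}-t\Big),\qquad x_u=\frac{\sqrt d}{d'}\sum_{e\ni u}J_ey_{w(e)},\qquad \hat z_u=\sgn(x_u-t').
\]
Choose $|t|\le1$ and then $|t'|\le0.1$ outside the exceptional sets of Lemma~\ref{lem:function}. By Lemmas~\ref{lem:field} and \ref{lem:function} we can multiply the bits of $R$ by $y$, and then those of $S$ by $\hat z$. So $z'=z\hat z$. The same two steps in reverse order undo this.

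To count errors, condition on the labels. A vertex of $R$ has $d(1+O(D^{-1/4}))$ links and a vertex of $S$ has $d'(1+O(D^{-1/4}))$. The exceptions form an expected fraction $e^{-\Omega(\sqrt D)}$ of the vertices and contribute $o(n)$ below. For a fixed string $z$ and a fixed set $E$ of vertices in $S$,
\[
\sum_{u\in E}z_ux_u=\frac d{d'}\sum_{w\in R}\Big(\frac{y_w}{\sqrt d}\sum_{e\ni w,\ u(e)\in E}J_ez_{u(e)}\Big).
\]
The terms in parentheses are independent and have bounded sub-Gaussian norm. The local limit theorem for sums of signs gives
\[
\E[J_ez_{u(e)}y_{w(e)}]=\frac{c+o(1)}{\sqrt d},\qquad c=\sqrt{2/\pi}\,e^{-t^2/2}>0.4 .
\]
There are $4^{\delta n(1+o(1))}$ pairs $(z,E)$. A union bound shows that, except with probability exponentially small in $n$, all of them satisfy
\[
\sum_{u\in E}z_ux_u\ge c\,\#E-\frac{\delta}{|R|}\,O\big(n\sqrt{\delta|R|}\big)-o(n).
\]
This covers the actual string $z$, however it depends on the signs. Take $E=\{u:\hat z_u\ne z_u\}$. On this set $z_ux_u\le0.1$, and the bound follows.
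\end{proof}

\subsection{Computing the messages}

Reserve a set of colours $\mathcal R$ of small measure $\varrho$. Split it into equal parts: idle sets $I_1,\dots,I_{q-2}$, and registers $R_{j,i}$ for $1\le j<N$ and $1\le i<q$.

\begin{lemma}\label{lem:messages}
Let $1\le j\le N$. Let $T$ be disjoint from $\mathcal R$, and let $\Lambda\supseteq\mathcal R\cup T$. Suppose $P$ is classical outside $\Lambda$, and has bits $+1$ on the idle sets and on all $R_{j',i}$ with $j'<j$. Then $\zeta^1_u[\Lambda],\dots,\zeta^j_u[\Lambda]$ are available on $T$.
\end{lemma}

\begin{proof}
For $j=1$ the array is part of the label. Assume the lemma for $j$, and its hypotheses for $j+1$. By \eqref{eq:mp} and $M_0=0$, it suffices to show that
\[
x_u=\frac1{\sqrt D}\sum_{\substack{e\ni u,\ |e|=k\\ e\setminus u\text{ avoids }\Lambda}}J_e\prod_{v\in e\setminus u}M^{r}_{v\to e}[\Lambda]
\]
is available for every size $k$ and every $1\le r\le j$.

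Split the complement of $\Lambda$ into ordered cells of equal measure $\delta$. Fix distinct cells $S_1<\dots<S_{k-1}$ and thresholds $t_1,\dots,t_{k-1}$. Put $\Lambda'=\Lambda\cup\bigcup_iS_i$. Perform these steps.
\begin{enumerate}
\item Clear each $S_i$ by Lemma~\ref{lem:clear}, using the register $R_{j,i}$. Call the new bits $z^{(i)}_v$. We use the same clearing operation whenever the same cell occurs in position $i$.
\item Multiply the bits of each $S_i$ by $\sgn\big(M_r(\zeta_v[\Lambda'],\omega_v)-t_i\big)$. This is possible by the induction hypothesis for $(S_i,\Lambda')$ and Lemma~\ref{lem:function}, for all but countably many $t_i$.
\item Rotate $T$ by the field of $S_1,\dots,S_{k-1}$, using Lemma~\ref{lem:field}.
\item Repeat step 2, and then undo step 1.
\end{enumerate}
Only $T$ has changed, and its contents were arbitrary. So the field used in step 3 is available.

Pick one admissible threshold in each of $K$ equal subintervals of $[-1,1]$. The average of $\sgn(M-t)$ over these thresholds is within $2/K$ of $M$. Average over $t_1,\dots,t_{k-1}$ separately, and sum over all tuples of cells. This shows that
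\[
\tilde x_u=\frac1{\sqrt D}\sum_eJ_e\prod_{i=1}^{k-1}z^{(i)}_{v_i}\,\tilde M_{v_i,e}
\]
is available. The sum is over those hyperedges $e=\{u,v_1,\dots,v_{k-1}\}$ in $x_u$ whose vertices $v_i$ lie in distinct cells, listed in order. The number $\tilde M_{v,e}$ is a function of $M^r_{v\to e}[\Lambda']$ and lies within $2/K$ of it. Here we used $\zeta_v[\Lambda']=\zeta_{v\to e}[\Lambda']$, which holds because $e$ contains $u\in\Lambda$.

No $\tilde M_{v,e}$ involves the sign of a hyperedge that meets $T$. Condition on the labels and on all other signs, and apply \eqref{eq:union} over all possible strings $z^{(1)},\dots,z^{(k-1)}$. By Lemma~\ref{lem:clear}, summed over cells, the actual strings equal $-1$ on an expected fraction $O(\sqrt\delta)$ of the vertices, with $\varrho$ fixed. So deleting the factors $z^{(i)}$ changes $\tilde x$ by $O(\delta^{1/4})$ in norm.

What remains differs from $x_u$ by a sum of orthogonal terms. By \eqref{eq:stable}, and because only a fraction $O(\delta)$ of the hyperedges were dropped, its second moment is $O(\delta+K^{-2})$. Letting $\delta\to0$ and $K\to\infty$ shows that $x$ is available.
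\end{proof}

\paragraph{Proof of Theorem~\ref{thm:sim}.} A label gate takes $\ket+^{\otimes n}$ to the configuration with all bits $+1$. Split the complement of $\mathcal R$ into finitely many sets $T$ of measure at most $\varrho$. For each $T$ in turn, use Lemmas~\ref{lem:messages} and \ref{lem:function} to multiply its bits by
\[
\sgn\big(\varphi(\zeta_u[\mathcal R\cup T],\omega_u)-\tau_u\big).
\]
The threshold zero is admissible because $\tau_u$ is independent of the other term and has a bounded density. After each turn the configuration is classical and $\mathcal R$ holds $+1$'s, so the next turn is allowed.

By \eqref{eq:stable}, the final string differs from $z^0$ on an expected fraction $O(\sqrt\varrho)$ of the vertices. By the definition of $\leadsto$, some labelled circuit outputs this string up to an expected fraction $\sqrt\varrho$ of errors. By \eqref{eq:energycont} and Lemma~\ref{lem:energy}, its value is at least $\mathcal E(\varphi)-O(\varrho^{1/4})$. Now take $\varrho$ small. \qed

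\section{Proof that incremental algorithms reach the threshold}\label{sec:dual}

We prove Theorem~\ref{thm:dual}. Ref.~\cite{AMS} builds the required martingale from a minimizer of $\mathcal P$. We obtain it from a separating hyperplane instead.

Let $L=N-1$ and $t_j=j/L$. Put $w_j=\sqrt{\xi'(t_j)-\xi'(t_{j-1})}$ for $j\le L$, and $w_N=w_L$. These weights are positive and nondecreasing.

A \emph{control} is a joint law of $(M_j,\zeta_j)_{j\le N}$ such that, in the filtration $\mathcal F_j$ that these variables generate,
\begin{itemize}
\item $M$ is a martingale with $M_0=0$ and $M_N=\pm1$;
\item $\zeta_j$ is standard normal and independent of $\mathcal F_{j-1}$.
\end{itemize}
It is enough to check these conditions in any larger filtration. They are linear in the law and closed under weak limits, so the controls form a compact convex set. The quantities
\[
s_j=\E M_j^2,\qquad \mathcal V=\sum_{j=1}^Nw_j\,\E[M_N\zeta_j]
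\]
are continuous and linear on this set.

\begin{lemma}\label{lem:ahead}
Some control has $\mathcal V\ge(1-1/N)\ALG_\xi$ and $s_j\ge j/N$ for all $j$.
\end{lemma}

\begin{proof}
Given $\lambda_1,\dots,\lambda_L\ge0$, let $\mu\in\mathcal L$ be constant on each $[t_{j-1},t_j)$, with $\frac12\int_{t_{j-1}}^{t_j}\xi''\mu=\lambda_j$. The Cole--Hopf transform solves \eqref{eq:pde}. The solution is even and convex in $x$, smooth in $x$ for $t<1$, and has $|\Phi_x|\le1$. We use the standard diffusion \cite{AC}
\[
dx_t=\xi''\mu\,\Phi_x(t,x_t)\,dt+\sqrt{\xi''}\,d\mathsf B_t,\qquad x_0=0,
\]
where $\mathsf B$ is Brownian motion. By It\^o's formula, $M(t)=\Phi_x(t,x_t)$ is a martingale started at $0$, and
\[
\Phi(0,0)=\E|x_1|-\frac12\int_0^1\xi''\mu\,\E M(t)^2dt .
\]
Its limit at $t=1$ satisfies $M(1)x_1=|x_1|$. Substituting the equation for $x_1$ gives
\begin{equation}\label{eq:lagrange}
\mathcal P(\mu)=\E\Big[M(1)\int_0^1\sqrt{\xi''}\,d\mathsf B\Big]+\frac12\int_0^1\xi''\mu\,\big(\E M(t)^2-t\big)dt .
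\end{equation}
For $j\le L$ set $M_j=M(t_j)$ and $\zeta_j=w_j^{-1}\int_{t_{j-1}}^{t_j}\sqrt{\xi''}\,d\mathsf B$. Let $M_N$ be a sign with conditional mean $M_L$, and let $\zeta_N$ be independent of everything else. This is a control. Since $\E M(t)^2$ is nondecreasing, \eqref{eq:lagrange} shows that it satisfies
\begin{equation}\label{eq:separate}
\mathcal V-\ALG_\xi+\sum_{j\le L}\lambda_j(s_j-t_{j-1})\ge0 .
\end{equation}

The vectors $(\mathcal V-\ALG_\xi,\ s_1-t_0,\dots,s_L-t_{L-1})$ of all controls form a compact convex set. If it missed the nonnegative orthant, some linear functional with nonnegative coefficients would be strictly negative on it. By compactness we could take the first coefficient positive, and this contradicts \eqref{eq:separate}. So some control has $\mathcal V\ge\ALG_\xi$ and $s_j\ge(j-1)/L$ for all $j\le N$.

Mix this control, with weights $L/N$ and $1/N$, with the control in which $M_1=\dots=M_N$ is an independent fair sign. The mixture has the stated properties.
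\end{proof}

The martingale of Lemma~\ref{lem:ahead} may gain variance too early. The next lemma slows it down at no cost. It is a discrete counterpart of the argument in Ref.~\cite{AMS} that a minimizer has no gaps in its support.

\begin{lemma}\label{lem:slow}
Some control has $\mathcal V\ge(1-1/N)\ALG_\xi$ and $s_j=j/N$ for all $j$.
\end{lemma}

\begin{proof}
Among the controls of Lemma~\ref{lem:ahead}, take one that minimizes $\sum_js_j$. Equality $s_j=j/N$ holds at $j=0$ and $j=N$. Suppose it holds at $l$ and at $r\ge l+2$, and fails at every index in between.

Let $\Sigma=\sum_{l<i\le r}w_i\zeta_i$. Using fresh randomness, draw $\zeta'_{l+1},\dots,\zeta'_r$ from the standard normal law conditioned on $\sum_iw_i\zeta_i'=\Sigma$. These variables are independent standard normals, independent of $\mathcal F_l$. Replace $\zeta_i$ by $\zeta_i'$ for $l<i\le r$. For $l<j<r$, replace $M_j$ by
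\[
M_j'=\E[M_r\mid\mathcal F_l,\zeta'_{l+1},\dots,\zeta'_j].
\]
The result is a control with the same $\mathcal V$. To check this, use the displayed $\sigma$-fields for $l<j<r$, and $\mathcal F_j$ enlarged by $\zeta'$ for $j\ge r$.

Expand $\E[M_r\mid\mathcal F_l,\Sigma]$ in the orthonormal Hermite polynomials of $\Sigma$. The coefficients $a_k$ are $\mathcal F_l$-measurable, and $a_0=M_l$. Let $\pi_j$ be the fraction of the variance of $\Sigma$ carried by $\zeta'_{l+1},\dots,\zeta'_j$. Since the weights are nondecreasing, $\pi_j\le(j-l)/(r-l)$. Hence
\[
\E M_j'^2=\sum_{k\ge0}\pi_j^k\,\E a_k^2\le s_l+\pi_j(s_r-s_l)\le j/N<s_j .
\]
Mixing in a small amount of the new control preserves all constraints and lowers $\sum_js_j$. This is a contradiction.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:dual}.} Take the control of Lemma~\ref{lem:slow}. Sample each $M_j$ from its conditional law given the past and $\zeta_j$, using $\omega_j$. This writes $M_N$ as a rule $\varphi(\zeta,\omega)$ with $s_j=j/N$.

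For $j\ge2$, both $w_j^2$ and $\rho_{j-1}^2$ equal $\xi''(j/N)/N+O(N^{-2})$, so $(w_j-\rho_{j-1})^2=O(N^{-2})$. Also $w_1^2=O(1/N)$. Bessel's inequality gives $\sum_j\E[\varphi\zeta_j]^2\le1$. By Cauchy--Schwarz, $|\mathcal V-\mathcal E(\varphi)|=O(N^{-1/2})$. \qed

\section{Discussion}

At high constant depth, the QAOA does at least as well as incremental message passing on Max-$q$-XORSAT and on every mixed Ising spin glass without external field. So the shortfall from $\ALG$ seen in numerical studies \cite{BKS} does not persist as the depth grows. Two parts of the proof have separate consequences. Theorem~\ref{thm:labels} shows that arbitrary single-qubit gates, even ones that depend on random vertex labels, do not improve the limiting value. Theorem~\ref{thm:dual} and Lemma~\ref{lem:energy} give a classical local algorithm that approaches $\ALG$ on these hypergraphs with no assumption about a minimizer.

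Several questions remain. Our circuits use very large angles and deeply nested subroutines, and they do not resemble the smooth schedules found numerically. Do smooth schedules also reach $\ALG$, and is a depth polynomial in $1/\eta$ enough for accuracy $\eta$? We have proved only a lower bound, and the upper bounds quoted above concern even interactions. Can the QAOA exceed $\ALG$ when $q$ is odd? Finally, the large displacements used in Section~\ref{sec:labels} exist only when $D$ is large. Does the QAOA match every classical local algorithm at a fixed degree?

\begin{thebibliography}{99}
\bibitem{FGG} E.~Farhi, J.~Goldstone and S.~Gutmann, ``A quantum approximate optimization algorithm,'' arXiv:1411.4028.
\bibitem{BFMVZ} J.~Basso, E.~Farhi, K.~Marwaha, B.~Villalonga and L.~Zhou, ``The quantum approximate optimization algorithm at high depth for MaxCut on large-girth regular graphs and the Sherrington-Kirkpatrick model,'' TQC 2022, arXiv:2110.14206.
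\bibitem{OAI} OpenAI, ``QAOA attains the SK ground-state energy in the thermodynamic-first limit,'' preprint, September 25, 2026, \url{https://github.com/openai/math}.
\bibitem{CLSS} C.-N.~Chou, P.~J.~Love, J.~S.~Sandhu and J.~Shi, ``Limitations of local quantum algorithms on random Max-$k$-XOR and beyond,'' arXiv:2108.06049.
\bibitem{BGMZ} J.~Basso, D.~Gamarnik, S.~Mei and L.~Zhou, ``Performance and limitations of the QAOA at constant levels on large sparse hypergraphs and spin glass models,'' arXiv:2204.10306.
\bibitem{AMS} A.~El Alaoui, A.~Montanari and M.~Sellke, ``Optimization of mean-field spin glasses,'' \emph{Ann. Probab.} 49 (2021).
\bibitem{CHM} A.~Chen, N.~Huang and K.~Marwaha, ``Local algorithms and the failure of log-depth quantum advantage on sparse random CSPs,'' arXiv:2310.01563.
\bibitem{HS} B.~Huang and M.~Sellke, ``Tight Lipschitz hardness for optimizing mean field spin glasses,'' FOCS 2022.
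\bibitem{BKS} S.~Boulebnane, A.~Khan, P.~Subrahmanya, D.~Herman, E.~Farhi, B.~Villalonga and R.~Shaydulin, ``Decoupling of the QAOA into independent spin-boson systems and high-depth performance on pure and mixed spin glasses,'' arXiv:2609.40309.
\bibitem{Chen} H.-B.~Chen, ``FRSB in the SK spin glass: convergence to full-interval support at zero temperature,'' arXiv:2607.18032.
\bibitem{JMSS} C.~Jones, K.~Marwaha, J.~S.~Sandhu and J.~Shi, ``Random Max-CSPs inherit algorithmic hardness from spin glasses,'' ITCS 2023.
\bibitem{Mon} A.~Montanari, ``Optimization of the Sherrington-Kirkpatrick Hamiltonian,'' FOCS 2019.
\bibitem{AMS2} A.~El Alaoui, A.~Montanari and M.~Sellke, ``Local algorithms for maximum cut and minimum bisection on locally treelike regular graphs of large degree,'' arXiv:2111.06813.
\bibitem{BKL} S.~Boulebnane, A.~Khan, M.~Liu, J.~Larson, D.~Herman, R.~Shaydulin and M.~Pistoia, ``Spin-boson mapping of the quantum approximate optimization algorithm,'' arXiv:2505.07929.
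\bibitem{Ben} C.~H.~Bennett, ``Logical reversibility of computation,'' \emph{IBM J. Res. Dev.} 17 (1973).
\bibitem{BCKLS} H.~Buhrman, R.~Cleve, M.~Kouck\'y, B.~Loff and F.~Speelman, ``Computing with a full memory: catalytic space,'' STOC 2014.
\bibitem{PV} Y.~Plan and R.~Vershynin, ``Robust 1-bit compressed sensing and sparse logistic regression: a convex programming approach,'' \emph{IEEE Trans. Inf. Theory} 59 (2013).
\bibitem{AC} A.~Auffinger and W.-K.~Chen, ``The Parisi formula has a unique minimizer,'' \emph{Commun. Math. Phys.} 335 (2015).
\bibitem{LK} J.-S.~Li and N.~Khaneja, ``Control of inhomogeneous quantum ensembles,'' \emph{Phys. Rev. A} 73, 030302 (2006).
\end{thebibliography}

\appendix
\section{A lemma on single-qubit control}

The following is the ensemble-control argument of Li and Khaneja \cite{LK}. Let $\mathcal G$ be a group of $SU(2)$-valued functions on some domain, closed under uniform limits. Let $\mathfrak g$ be the set of bounded functions $H$, with traceless Hermitian values, such that $e^{-itH}\in\mathcal G$ for all real $t$.

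\begin{lemma}\label{lem:control}
\begin{enumerate}[label=(\alph*)]
\item Suppose the domain is a compact interval in $(0,\infty)$ with coordinate $g$, and $X,gZ\in\mathfrak g$. Then $\mathfrak g$ contains every continuous $H$.
\item Suppose the domain consists of pairs $(x,\ell)$ with $x\in[-K,K]^k$. Suppose $\mathfrak g$ contains $x_i\sigma$ and $a(\ell)\sigma$ for all $i$, all Pauli matrices $\sigma$ and all bounded measurable $a$. Then $\mathfrak g$ contains $F(x,\ell)\sigma$ for every bounded measurable $F$ that is Lipschitz in $x$ uniformly in $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product formulas for sums and commutators converge uniformly on bounded sets of matrices. So $\mathfrak g$ is a uniformly closed real vector space, and it is closed under $i[\cdot,\cdot]$.

For (a), repeated commutators with $gZ$ give $g^{2j}X$ for all $j\ge0$. By the Weierstrass theorem, $a(g)X\in\mathfrak g$ for every continuous $a$. Since $g$ does not vanish, a commutator with $gZ$ gives every $a(g)Y$. A commutator with $X$ then gives every $a(g)Z$.

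For (b), the functions $F$ such that $F\sigma\in\mathfrak g$ for all $\sigma$ form an algebra, because $[FX,F'Y]=2iFF'Z$ and cyclically. This algebra contains every polynomial in $x$ whose coefficients are bounded measurable functions of $\ell$. The Bernstein polynomials of $F(\cdot,\ell)$ have this form, and they converge uniformly in $(x,\ell)$.
\end{proof}

\end{document}
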